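\documentclass[10pt]{article}
\usepackage[a4paper,scale=0.80]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Prob}{P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\law}{law}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{{\mathrm T}}
\newcommand{\nF}[1]{\|#1\|_{\mathrm F}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title{Optimal online principal subspace estimation\\ and the exact cost of limited memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
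\maketitle

\begin{abstract}
The subspace online PCA iteration estimates a $p$-dimensional principal subspace in $\R^d$ from one sample at a time. Liang, Guo, Wang, Li and Lin bounded its error for sub-Gaussian data by the minimax rate times a logarithm. We determine the leading term of its risk from a random initial guess. With suitable stepsizes the logarithm disappears, and an average of the iterates attains the risk of classical PCA with constant one. In the spiked model with gap $\gamma\le1$, this happens once the sample size is large compared with $\gamma^{-2}d\ln(d/p)$, uniformly in $p\le d/2$. We then show that the remaining logarithm is forced by the lack of memory, and we find its coefficient. For arbitrary one-pass algorithms with $M$ bits of memory, where $pd\ln^7d\le M\le d^2$, the threshold for recovering the subspace is $\gamma^{-2}d\,[\ln(d^2/M)+O(\ln\ln d)]$ samples. In particular, no algorithm with nearly linear memory improves on the known threshold of Oja's vector iteration, even in the leading constant.
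\end{abstract}

\section{Introduction}\label{sec:intro}

Principal component analysis (PCA) summarizes a distribution on $\R^d$ by the span of the $p$ leading eigenvectors of its covariance matrix. The classical estimator works with the empirical covariance matrix, which has $d^2$ entries. The online iteration of Oja \cite{Oja}, and its subspace version by Oja and Karhunen \cite{OK}, read each sample once and keep only a $d\times p$ matrix. The basic question is what this saving costs statistically.

For sub-Gaussian data, Li et al.\ \cite{LWLZ} ($p=1$) and Liang et al.\ \cite{LGWLL} (general $p$) obtained error bounds within a factor $\ln n$ of the minimax rate, where $n$ is the sample size. Later work removed this factor \cite{Liang,PRS} and sharpened the remainder \cite{XL}. These results need many more samples than classical PCA before they apply. Some loss is real: Dey \cite{Dey} showed that Oja's vector iteration needs order $d\ln d$ samples in the spiked model, where order $d$ suffices offline. To our knowledge, it was not known whether another algorithm with small memory could avoid this loss.

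In this paper we address both the error and the sample size. First, we give a two-sided formula for the risk of the subspace iteration. It leads to an online estimator with the same leading risk as classical PCA, under a sample size condition that in the spiked model exceeds the offline one by a single logarithm. Second, we prove that every streaming algorithm with $d^{2-\Omega(1)}$ bits of memory must pay such a logarithm, and we compute the leading constant as a function of the memory.

Section~\ref{sec:related} reviews earlier results. Section~\ref{sec:alg} describes the iteration and the streaming model. Section~\ref{sec:main} states three theorems and explains the methods. The proofs occupy Sections~\ref{sec:upper} and~\ref{sec:lower}, and Section~\ref{sec:concl} concludes. The appendix contains the algorithm that matches our lower bound.

\emph{Notation.}
We write $|\cdot|$, $\|\cdot\|_2$ and $\nF{\cdot}$ for the Euclidean, spectral and Frobenius norms, and $\ip{A,B}=\tr A^\T B$. The orthogonal projector onto a subspace $E$ is $\Pi_E$. The diagonal matrix of canonical angles between the ranges of $U$ and $V$ is $\Theta(U,V)$. If $V\in\R^{d\times p}$ has top $p\times p$ block $V_1$ and bottom block $V_2$, then $\mathscr T(V)=V_2V_1^{-1}$. Its singular values are the tangents of the angles between $V$ and the span of the first $p$ coordinates. For an event $\mathbb H$, $\E\{Y;\mathbb H\}=\E[Y\mathbf 1_{\mathbb H}]$. Relative entropy and mutual information, in nats, are $\KL$ and $\mathrm I$. The letters $c,C$ denote positive constants that may change from line to line.

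\section{Related Work}\label{sec:related}

Let $X\in\R^d$ be centered, with covariance $\Sigma$, eigenvalues $\lambda_1\ge\dots\ge\lambda_d>0$ and orthonormal eigenvectors $u_1,\dots,u_d$. Suppose that $\gamma:=\lambda_p-\lambda_{p+1}>0$. We estimate the range of $U_*=[u_1,\dots,u_p]$, whose projector is $P_*$, from independent copies $X^{(1)},X^{(2)},\dots$ of $X$. With sums over $j\le p<i$, put
\[
g_{ij}=\lambda_j-\lambda_i,\quad h_{ij}=\E[(u_i^\T X)^2(u_j^\T X)^2],\quad
\varphi=\sum_{i,j}\frac{\lambda_i\lambda_j}{g_{ij}},\quad
\Psi=\sum_{i,j}\frac{h_{ij}}{g_{ij}^2}.
\]
For classical PCA, the limiting law of $n\nF{\sin\Theta}^2$ has mean $\Psi$; see \cite{And} for the Gaussian case, where $h_{ij}=\lambda_i\lambda_j$. The standard test case is the \emph{spiked model}
\begin{equation}\label{eq:spiked}
X\sim\mathcal N(0,I+\gamma P_*).
\end{equation}
For $\gamma\le1$ and $p\le d/2$, its minimax risk has order $p\min\{1,d/(\gamma^2n)\}$ \cite{VL}.

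The main result of \cite{LGWLL} uses a random initial guess and the stepsize $\beta=3\ln N/(2\gamma N)$. It states that, on an event $\mathbb H_*$ of high probability,
\begin{equation}\label{eq:source}
\E\{\nF{\tan\Theta(U^{(N)},U_*)}^2;\mathbb H_*\}\le C_*\,\frac{\varphi}{\gamma}\,\frac{\ln N}{N},\qquad C_*\to24\psi^4,
\end{equation}
where $\psi$ is the sub-Gaussian norm. Among other conditions, $d\beta^{1-3\varepsilon}$ must be small for some $\varepsilon>0$. Liang \cite{Liang} removed the factor $\ln N$ by varying the stepsize.

Xu and Li \cite{XL} proved a linearization of the iterates and spectral norm bounds that are sharp up to logarithms. In \eqref{eq:spiked} with $\gamma\le1$, they require $N\gtrsim\gamma^{-2}p^3d\ln^4N$. Pham, Rinaldo and Sarkar \cite{PRS} showed, for bounded data, that Polyak--Ruppert averaging \cite{PJ} achieves a constant multiple of $\Psi/N$ to first order. Their method does not need to know $\gamma$, but its sample size condition is more than quadratic in the almost sure bound on $|X|^2$. Other analyses under boundedness or variance assumptions include \cite{JJKNS,AZL,HNW,GKTY}.

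The sample size $d\ln d$ already appears in the block method of Mitliagkas, Caramanis and Jain \cite{MCJ}. For $p=1$ and fixed $\gamma$, Dey \cite{Dey} located the transition of Oja's iteration in \eqref{eq:spiked} for constant stepsizes of order $1/d$. With the best such stepsize it occurs at $\gamma^{-2}d\ln d$. Memory lower bounds are known for sparse PCA \cite{Sha,GHPS}, tensor PCA \cite{DH} and adversarial streams \cite{PX}. Simchowitz, El Alaoui and Recht \cite{SER} proved a logarithmic lower bound for algorithms limited to matrix-vector queries. These results do not cover arbitrary streaming algorithms in \eqref{eq:spiked}.

\section{Subspace Online PCA and Streaming Algorithms}\label{sec:alg}

We study the iteration of \cite{OK,LGWLL} with deterministic stepsizes $\beta_n>0$:
\begin{equation}\label{eq:oja}
\widetilde U^{(n)}=\bigl(I+\beta_nX^{(n)}(X^{(n)})^\T\bigr)U^{(n-1)},\qquad
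U^{(n)}=\widetilde U^{(n)}\bigl[(\widetilde U^{(n)})^\T\widetilde U^{(n)}\bigr]^{-1/2}.
\end{equation}
Throughout, $U^{(0)}$ has orthonormal columns, and its range is uniformly distributed and independent of the data. For $2m<N$, the \emph{averaged estimator} $\widehat U$ is an orthonormal polar factor of
\begin{equation}\label{eq:avg}
\frac1{N-2m}\sum_{t=2m+1}^NU^{(t)}(U^{(t)})^\T U^{(2m)}.
\end{equation}
This sum can be accumulated with $O(pd)$ stored numbers.

The range of $U^{(n)}$ is that of $F_nG$, where $F_n$ is the product of the first $n$ update matrices and $G\in\R^{d\times p}$ is standard Gaussian. The next lemma separates the effect of $G$ from that of the data.

\begin{lemma}\label{lm:alg}
Let $F=\begin{bsmallmatrix}A&B\\A'&B'\end{bsmallmatrix}\in\R^{d\times d}$ with $A\in\R^{p\times p}$ invertible. Put $T=A'A^{-1}$ and $S=B'-TB$.
\begin{enumerate}
\item If $G=\begin{bsmallmatrix}G_1\\G_2\end{bsmallmatrix}$ and $AG_1+BG_2$ is invertible, then $\mathscr T(FG)=T+SG_2(AG_1+BG_2)^{-1}$.
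\item Let $X=\begin{bsmallmatrix}x\\y\end{bsmallmatrix}$, $z=x+T^\T y$ and $w=y-Tx$, and suppose that $\theta=(1+\beta z^\T x)^{-1}$ exists. The matrices associated with $(I+\beta XX^\T)F$ satisfy
\[
A_+^{-1}=A^{-1}(I-\beta\theta xz^\T),\qquad T_+=T+\beta\theta wz^\T,\qquad S_+=(I+\beta\theta wy^\T)S.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from $[-T,I]F=[0,S]$. For the second, $A_+=(I+\beta xz^\T)A$ and $A'_+=(T+\beta yz^\T)A$. The Sherman--Morrison formula gives $A_+^{-1}$ and $T_+$. Since $y-T_+x=\theta w$, we have $[-T_+,I](I+\beta XX^\T)=(I+\beta\theta wy^\T)[-T,I]$, which gives $S_+$.
\end{proof}

Our lower bound concerns a much larger class of procedures.

\begin{definition}
An \emph{$M$-bit streaming algorithm} has a state in $\{0,1\}^M$. At time $t$, the new state is a measurable function of the old state and $X^{(t)}$. The output is a $p$-dimensional subspace determined by the final state. These functions may depend on $t$, on $d,p,\gamma$ and the sample size, and on a random seed independent of $P_*$ and the data. Computation is unrestricted.
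\end{definition}

\section{Main Results}\label{sec:main}

For the upper bounds we keep the distributional hypothesis of \cite{LGWLL}.

\begin{assumption}\label{asm}
$\E X=0$, $\gamma>0$, and for some $\psi<\infty$ we have $\E\exp\{(v^\T\Sigma^{-1/2}X)^2/\psi^2\}\le2$ for all unit vectors $v$.
\end{assumption}

Define an effective dimension, a reference sample size and a majorant of $\varphi$ by
\[
r=p+\sum_{i>p}\frac{\lambda_i}{\lambda_1},\qquad n_*=\frac{\lambda_1^2r}{\gamma^2},\qquad
\varphi^*=p\sum_{i>p}\frac{\lambda_i\lambda_p}{g_{ip}}.
\]
Then $r\le d$ and $\varphi\le\varphi^*\le p(d-p)\lambda_p\lambda_{p+1}/\gamma$. If $\lambda_1=\lambda_p$, then $\varphi^*=\varphi$.

\subsection{Three Main Theorems}

The first theorem identifies the risk of \eqref{eq:oja}. Put
\[
\rho_t=n_*\gamma\beta_t,\qquad \Gamma_n=\gamma\sum_{t\le n}\beta_t,\qquad
v_n=\sum_{i,j}h_{ij}\sum_{t=1}^n\beta_t^2\prod_{s=t+1}^n(1-\beta_sg_{ij})^2 .
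\]

\begin{theorem}\label{thm:risk}
Under Assumption~\ref{asm}, there are $c,C>0$, depending only on $\psi$, with the following property. Suppose that
\begin{equation}\label{eq:steps}
\rho_1\le c,\qquad 0\le\beta_{t+1}^{-1}-\beta_t^{-1}\le\gamma/2\quad\text{for all }t.
\end{equation}
Let $\delta_n=\sum_{t\le n}e^{-cr/\rho_t}$ and $\omega_n=(d/p)^{1/6}e^{-\Gamma_n/4}+\delta_n$. Then for every $n$ we have $v_n\le C\beta_n\varphi$ and
\begin{equation}\label{eq:risk}
\Bigl|\bigl(\E\nF{\sin\Theta(U^{(n)},U_*)}^2\bigr)^{1/2}-v_n^{1/2}\Bigr|\le C(\rho_n\beta_n\varphi^*+p\,\omega_n)^{1/2}.
\end{equation}
Moreover, for every $n$ and $\delta\in(0,1)$ there is an event $\mathbb H$ with $\Prob(\mathbb H)\ge1-\delta-2\delta_n$ such that
\begin{equation}\label{eq:tan}
\E\{\nF{\tan\Theta(U^{(n)},U_*)}^2;\mathbb H\}^{1/2}\le v_n^{1/2}+C(\rho_n\beta_n\varphi^*)^{1/2}+C\delta^{-2}p^{3/2}d^{1/2}e^{-3\Gamma_n/4}.
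\end{equation}
\end{theorem}

\begin{remark}
The expectation in \eqref{eq:risk} excludes no event. The remainder $\rho_n\beta_n\varphi^*$ has order $\beta_n^2$, against $\beta^{3/2-7\varepsilon}$ in \cite{LGWLL}. For a fixed Gaussian distribution and the stepsize of \eqref{eq:source}, inequality \eqref{eq:tan} replaces the limiting constant $24\psi^4$ by $3/4$.
\end{remark}

The second theorem chooses the stepsizes. As in \cite{LGWLL}, the choice uses $\gamma$ and the sample size.

\begin{theorem}\label{thm:opt}
Under Assumption~\ref{asm}, let $\delta\in(0,1/2)$ and $b=\ln(d/(p\delta))$. Let $m$ be an integer with
\begin{equation}\label{eq:size}
C\,\frac{\lambda_1^2}{\gamma^2}\Bigl(r+\ln\frac N\delta\Bigr)b\le m\le\frac N4,
\qquad\text{and take}\qquad
\frac1{\beta_t}=\frac\gamma2\min\Bigl\{m,\ \frac m{2b}+(t-m)_+\Bigr\}.
\end{equation}
Put $\mathcal R=n_*\varphi^*/(\gamma m^2)+p\delta$. Then, with $C$ depending only on $\psi$,
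\begin{align}
\E\nF{\sin\Theta(U^{(N)},U_*)}^2&\le C\Bigl(\frac{\varphi}{\gamma m}+\mathcal R\Bigr),\label{eq:last}\\
\bigl(\E\nF{\sin\Theta(\widehat U,U_*)}^2\bigr)^{1/2}&\le\Bigl(\frac{\Psi}{N-3m}\Bigr)^{1/2}+C\mathcal R^{1/2}.\label{eq:eff}
\end{align}
If $\delta\le d^{-2}$, the right side of \eqref{eq:last} also bounds $\E\{\nF{\tan\Theta(U^{(N)},U_*)}^2;\mathbb H\}$ for an event with $\Prob(\mathbb H)\ge1-3\sqrt\delta$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item With $m=\lfloor N/4\rfloor$, the right side of \eqref{eq:last} is at most
\[
C\frac{\lambda_p\lambda_{p+1}}{\gamma^2}\frac{p(d-p)}N+Cp\delta.
\]
\item For a fixed distribution, take $m=\lfloor N^{2/3}\rfloor$ and $\delta=N^{-2}$. The risk of $\widehat U$ is then at most $(1+o(1))\Psi/N$, as for classical PCA.
\item Consider \eqref{eq:spiked} with $e^{-d}\le\gamma\le1$ and $p\le d/2$, so that $n_*\asymp d/\gamma^2$. The bound $(1+o(1))\Psi/N$ holds whenever $N/(n_*\ln(d/p))\to\infty$, however $p$ and $d$ vary. To see this, take $\delta=(n_*/N)^2$ and let $m/N\to0$ slowly.
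\end{enumerate}
\end{remark}

In the spiked model, then, online and classical PCA differ only by the factor $\ln(d/p)$ in the sample size. The third theorem determines how far any streaming algorithm can reduce this factor.

\begin{theorem}\label{thm:mem}
Fix $\gamma_0\ge1$. In \eqref{eq:spiked}, let $0<\gamma\le\gamma_0$ and let the range of $P_*$ be uniformly distributed. There is a constant $C$, depending only on $\gamma_0$, such that the following hold.
\begin{enumerate}
\item The output $U$ of any $M$-bit streaming algorithm that reads $n$ samples satisfies
\begin{equation}\label{eq:lower}
\frac1p\E\nF{\cos\Theta(U,U_*)}^2\le C(\ln d)^{11}\,\frac{M+pd}{d^2}\,\exp\Bigl(\frac{\gamma^2n}{d}\Bigr).
\end{equation}
\item If $d\ge C$, $\gamma\ge1/d$ and $pd\ln^7d\le M\le d^2$, then some $M$-bit streaming algorithm reads
\[
n\le\frac d{\gamma^2}\Bigl(\ln\frac{d^2}M+C\ln\ln d\Bigr)
\]
samples and achieves $p^{-1}\E\nF{\cos\Theta(U,U_*)}^2\ge1-C/\ln\ln d$.
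\end{enumerate}
\end{theorem}

\begin{remark}
If $M\ge pd$ and $n\le\gamma^{-2}d\,[\ln(d^2/M)-12\ln\ln d]$, the overlap of every algorithm tends to zero. Thus, for fixed $p$ and $M=d^{1+\alpha}$ with $0<\alpha<1$, the best overlap jumps from $0$ to $1$ at $(1-\alpha)\gamma^{-2}d\ln d$ samples. For $p=1$ and $M=d^{1+o(1)}$, the lower bound equals the threshold that Dey \cite{Dey} found for Oja's iteration. For $p\le d^{1-\Omega(1)}$, it shows that the order of the sample size in Theorem~\ref{thm:opt} cannot be improved in the spiked model with $\gamma\le1$ by any algorithm with $d^{2-\Omega(1)}$ bits.
\end{remark}

\subsection{Discussion of the Proving Techniques}

The proof in \cite{LGWLL} follows the iterate through layers of a region far from $U_*$. We never analyze that region. By Lemma~\ref{lm:alg}, the iterate equals the trajectory started \emph{at} $U_*$, plus an explicit term that decays exponentially. Using the independence of a Gaussian start and the matrix product is an idea from \cite{JJKNS,AZL}. The tangent matrix and its linear drift are used in \cite{LGWLL,XL}. We control the reference trajectory in spectral norm and compute its variance entry by entry, which avoids extra powers of $p$ in the sample size.

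For the lower bound, we cut the stream into blocks of $\varepsilon d/\gamma^2$ samples and track the Fisher information of the posterior. We show that a block multiplies it by at most $1+\varepsilon+o(\varepsilon)$, and adds $1+M/d$ up to logarithms. Integration by parts against a resolvent produces the exact factor, together with a Hessian term. That term is controlled by sampling from the posterior and by entropy subadditivity on the orthogonal group \cite{BCLM}.

Several ingredients have precedents. Geometric growth of information underlies the query bound of \cite{SER}. The score of a message is treated as a conditional expectation in \cite{BHO}. Posterior replicas are used in \cite{OAI} for memory bounds in noiseless regression. Lemma~\ref{lm:sample} uses a form of Maurey's empirical method.

\section{Proofs of Theorems \ref{thm:risk} and \ref{thm:opt}}\label{sec:upper}

Constants in this section depend only on $\psi$. The upper bound on $\rho_1$ is chosen last.

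\subsection{Simplification}

Rotate so that $\Sigma=\operatorname{diag}(\Lambda_1,\Lambda_2)$ is diagonal, with $\Lambda_1$ of order $p$, and split $X^{(t)}=(x_t,y_t)$ accordingly. Put $\eta=\tr\Lambda_1$. Note that $\eta\le\tr\Sigma\le\lambda_1r$ and $\beta_t\lambda_1r\le\rho_t$.

For fixed $n$, let $\pi_t(g)=\prod_{s=t+1}^n(1-\beta_sg)$. Condition \eqref{eq:steps} gives $\beta_{t-1}(1-\beta_t\gamma/2)\le\beta_t$. Hence $\beta_{t-1}\le2\beta_t$ and $\beta_t\pi_t(\gamma/2)\le\beta_n$. Also $\pi_t(g)\le\pi_t(g/2)^2$, and $\sum_t\beta_t\pi_t(g)\le1/g$ by telescoping. Therefore, for $\gamma\le g\le\lambda_1$,
\begin{equation}\label{eq:sums}
\beta_t\pi_t(g)\le\beta_n,\qquad \sum_{t\le n}\beta_t^2\pi_t(g)^2\le\frac{\beta_n}g,\qquad \sum_{t\le n}\beta_t^2\pi_t(g)\le\frac{2\beta_n}g.
\end{equation}

The map $\cL_tT=T(I-\beta_t\Lambda_1)+\beta_t\Lambda_2T$ multiplies entry $(i,j)$ by $1-\beta_tg_{ij}$. Define the linear process
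\[
N_0=0,\qquad N_t=\cL_tN_{t-1}+\beta_ty_tx_t^\T.
\]
Each entry of $N_n$ is a sum of independent centered variables. By \eqref{eq:sums}, its squared $L_4$ norm is at most $C\beta_n\lambda_i\lambda_j/g_{ij}$. Thus
\begin{equation}\label{eq:N}
\E\nF{N_n}^2=v_n\le(\E\nF{N_n}^4)^{1/2}\le C\beta_n\varphi.
\end{equation}

Next we define a truncated version of the trajectory started at $U_*$. Let $T_0=0$. At step $t$ put
\[
\widehat T_t=T_{t-1}\mathbf 1_{\{\|T_{t-1}\|_2\le1\}},\quad z_t=x_t+\widehat T_t^\T y_t,\quad w_t=y_t-\widehat T_tx_t,\quad
\theta_t=\frac{\mathbf 1_{\{\beta_t|X^{(t)}|^2\le1/4\}}}{1+\beta_tz_t^\T x_t},
\]
where $\theta_t=0$ when the indicator vanishes. Write $\E_t$ for expectation given the first $t-1$ samples, and set
\begin{equation}\label{eq:T}
T_t=\cL_tT_{t-1}+\beta_t(D_t+K_t),\qquad D_t=\theta_tw_tz_t^\T-\E_t[\theta_tw_tz_t^\T],\qquad K_t=\E_t[(\theta_t-1)w_tz_t^\T].
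\end{equation}
We have $\E_t[w_tz_t^\T]=\Lambda_2\widehat T_t-\widehat T_t\Lambda_1$. So $T_t=T_{t-1}+\beta_t\theta_tw_tz_t^\T$ whenever $\|T_{t-1}\|_2\le1$. On the event
\[
\mathbb G_n=\{\|T_{t-1}\|_2\le1\text{ and }\beta_t|X^{(t)}|^2\le1/4\text{ for all }t\le n\},
\]
$T_n$ is therefore the matrix $T$ that Lemma~\ref{lm:alg} associates with $F_n$. We call the other matrices $A_n,B_n,S_n$.

\subsection{Estimates for One Step}

Given the past, all linear forms in $w_t$ and $z_t$ are sub-Gaussian, with norm at most $\psi$ times their standard deviation. Moreover,
\begin{equation}\label{eq:cov}
\E_t[z_tz_t^\T]\preceq2\Lambda_1,\qquad \E_t[w_tw_t^\T]=\Lambda_2+\widehat T_t\Lambda_1\widehat T_t^\T\preceq2\lambda_1I.
\end{equation}
By \cite{HKZ}, $\Prob(|X|^2>C(\tr\Sigma+\lambda_1u))\le e^{-u}$ for $u>0$. Hence
\begin{equation}\label{eq:big}
\Prob(\beta_t|X|^2>1/4)\le e^{-c/(\beta_t\lambda_1)}\le e^{-cr/\rho_t}.
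\end{equation}
When $\beta_t|X^{(t)}|^2\le1/4$, we have $\beta_t|z_t^\T x_t|\le1/2$ and $|\theta_t-1|\le2\beta_t|z_t||x_t|$. It follows that
\begin{equation}\label{eq:theta}
0\le\theta_t\le2,\qquad (\E_t|\theta_t-1|^4)^{1/4}\le C\beta_t\eta.
\end{equation}
H\"older's inequality now gives $|a^\T K_tb|\le C\beta_t\eta\,(\E_t(a^\T w_t)^2)^{1/2}(b^\T\Lambda_1b)^{1/2}$ for all vectors $a,b$. With $\tau_{it}=(\widehat T_t\Lambda_1\widehat T_t^\T)_{ii}$, we obtain
\begin{equation}\label{eq:bias}
\|K_t\|_2\le C\beta_t\eta\lambda_1,\qquad \sum_j\frac{(K_t)_{ij}^2}{\lambda_j}\le C\beta_t^2\eta^2(\lambda_i+\tau_{it}).
\end{equation}

\subsection{The Reference Trajectory and the Initial Guess}

\begin{lemma}\label{lm:op}
For every $n$, $\E\min\{1,\|T_n\|_2\}^4\le C\rho_n^2$ and $\Prob(\mathbb G_n^{\mathrm c})\le2\delta_n$.
\end{lemma}

\begin{proof}
Unroll \eqref{eq:T} and put $c_t=\beta_t\pi_t(\gamma)$. By its definition, $\cL_s$ is $1-\beta_s\gamma$ times a convex combination of maps $T\mapsto Q_2TQ_1$ with deterministic contractions $Q_1,Q_2$. The same holds for $\cL_n\cdots\cL_{t+1}$, with factor $\pi_t(\gamma)$. By \eqref{eq:sums} and \eqref{eq:bias}, the terms $K_t$ contribute at most $C\rho_n$ to $\|T_n\|_2$.

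Fix a unit vector $b\in\R^p$. Let $d_t=\beta_t(\cL_n\cdots\cL_{t+1}D_t)b$ and $m_t=d_1+\dots+d_t$. Given the past, $d_t$ is centered, and its unit linear forms have subexponential norm at most $Cc_t\lambda_1$. Also
\[
|d_t|\le c_t(\theta_t|w_t|\zeta_t+C\lambda_1),\qquad \theta_t^2|w_t|^2\le\min\{8|X^{(t)}|^2,\,2/\beta_t\},
\]
where $\zeta_t$ is a convex combination of variables $|z_t^\T Q_1b|$. Its sub-Gaussian norm is at most $C\lambda_1^{1/2}$.

Let $\mu=c_1r/\rho_n=c_1\gamma/(\beta_n\lambda_1^2)$ with $c_1$ small, and let $0<u\le1$. Both $\mu c_t$ and $\mu c_t^2/\beta_t$ are at most $c_1/\lambda_1$. In particular, $2\mu|d_t|^2\le Cc_1(1+\zeta_t^2/\lambda_1)$. When $|m_{t-1}|\le u$, we get
\[
\E_te^{4\mu\ip{m_{t-1},d_t}}\le e^{C\mu^2u^2c_t^2\lambda_1^2},\qquad \E_te^{2\mu|d_t|^2}\le1+C\mu c_t^2\lambda_1^2r.
\]
The second bound uses $e^s-1\le se^s$ and the Cauchy--Schwarz inequality. A further application of Cauchy--Schwarz bounds the conditional growth of $e^{\mu|m_t|^2}$. Stop when $|m_t|$ first exceeds $u$. Since $\sum_tc_t^2\le\beta_n/\gamma$,
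\[
\Prob(|m_n|>u)\le\exp\{-\mu u^2+Cc_1\mu u^2+Cc_1r\}\le\exp\{Cr-\mu u^2/2\}.
\]
The unit sphere of $\R^p$ has a $\frac12$-net with at most $5^p\le e^{2r}$ points. Therefore
\[
\Prob(\|T_n\|_2>2u+C\rho_n)\le\exp\{Cr-cru^2/\rho_n\}.
\]
Integration gives the moment bound. The choice $u=1/4$, together with \eqref{eq:big} and a union bound over time, gives the bound on $\Prob(\mathbb G_n^{\mathrm c})$.
\end{proof}

\begin{lemma}\label{lm:lin}
For every $n$, $\E\nF{T_n-N_n}^2\le C\rho_n\beta_n\varphi^*$.
\end{lemma}

\begin{proof}
Entry $(i,j)$ of $T_n-N_n$ is $\sum_t\beta_t\pi_t(g_{ij})(D_t-y_tx_t^\T+K_t)_{ij}$. The martingale difference $D_t-y_tx_t^\T$ is obtained by centering
\[
(\theta_t-1)w_tz_t^\T-\widehat T_tx_tz_t^\T+y_ty_t^\T\widehat T_t.
\]
By \eqref{eq:cov}, \eqref{eq:theta} and Lemma~\ref{lm:op},
\begin{equation}\label{eq:mart}
\E(D_t-y_tx_t^\T)_{ij}^2\le C\lambda_j(\rho_t\lambda_i+\E\tau_{it}).
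\end{equation}
Suppose that $\E\tau_{it}\le\lambda_i$ for $t\le n$; this is true for $n=1$. We have $\lambda_j/g_{ij}\le\lambda_p/g_{ip}$. So Cauchy--Schwarz, \eqref{eq:sums} and \eqref{eq:bias} yield
\begin{equation}\label{eq:rowbias}
\E\sum_j\Bigl(\sum_t\beta_t\pi_t(g_{ij})(K_t)_{ij}\Bigr)^2
\le\frac{2\beta_n\lambda_p}{g_{ip}}\sum_t\pi_t(g_{ip})\E\sum_j\frac{(K_t)_{ij}^2}{\lambda_j}
\le C\beta_n^2\eta^2\frac{\lambda_i\lambda_p}{g_{ip}^2}.
\end{equation}
Adding the martingale part and $N_n$ gives
\[
\E\tau_{i,n+1}\le\lambda_1\E\sum_j(T_n)_{ij}^2\le C\lambda_1\lambda_i\Bigl(\frac{\beta_n\eta}\gamma+\frac{\beta_n^2\eta^2\lambda_p}{\gamma^2}\Bigr)\le C\rho_n\lambda_i\le\lambda_i.
\]
This closes the induction, and shows that \eqref{eq:mart} is at most $C\rho_t\lambda_i\lambda_j$ for all $t$. By \eqref{eq:sums}, $\sum_t\rho_t\beta_t^2\pi_t(g)^2\le2\rho_n\beta_n/g$. So the martingale part of $T_n-N_n$ has mean square at most $C\rho_n\beta_n\varphi$. Since $\eta^2\le p\lambda_1^2r$, the sum of \eqref{eq:rowbias} over $i$ is at most $C\rho_n\beta_n\varphi^*$.
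\end{proof}

\begin{lemma}\label{lm:init}
On $\mathbb G_n$, let $\Delta_n=\mathscr T(U^{(n)})-T_n$, with singular values $\sigma_k(\Delta_n)$. Then
\[
\E\Bigl\{\sum_k\sigma_k(\Delta_n)^{1/3};\mathbb G_n\Bigr\}\le Cp(d/p)^{1/6}e^{-\Gamma_n/4},\qquad
\Prob\bigl(\mathbb G_n\cap\{\nF{\Delta_n}>C\delta^{-2}p^{3/2}d^{1/2}e^{-3\Gamma_n/4}\}\bigr)\le\delta.
\]
\end{lemma}

\begin{proof}
We have $\E_t[z_tx_t^\T]=\Lambda_1$ and $\E_t[w_ty_t^\T]=\Lambda_2$. By \eqref{eq:cov} and \eqref{eq:theta}, for unit vectors $a,b$,
\[
\E_t|a-\beta_t\theta_tz_tx_t^\T a|^2\le1-2\beta_t\lambda_p+C\beta_t\gamma\rho_t,\qquad
\E_t|b+\beta_t\theta_tw_ty_t^\T b|^2\le1+2\beta_t\lambda_{p+1}+C\beta_t\gamma\rho_t.
\]
Apply these to the rows of $A_{t-1}^{-1}$ and the columns of $S_{t-1}$. Lemma~\ref{lm:alg} gives
\begin{equation}\label{eq:AS}
\E\{\nF{A_n^{-1}}^2;\mathbb G_n\}\;\E\{\nF{S_nG_2}^2;\mathbb G_n\}\le p^2d\,e^{-3\Gamma_n/2}.
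\end{equation}
Write $A_nG_1+B_nG_2=HG'$ with $H=(A_nA_n^\T+B_nB_n^\T)^{1/2}$. Given the data, $G'$ is a standard Gaussian $p\times p$ matrix. Also $\Delta_n=S_nG_2(G')^{-1}H^{-1}$ and $\nF{H^{-1}}\le\nF{A_n^{-1}}$.

For $k\le\max\{1,p/2\}$, the $k$th smallest singular value of $G'$ is below $uk/\sqrt p$ with probability at most $(Cu)^{k^2}$ \cite{Sza}. The case $k=1$, Markov's inequality and \eqref{eq:AS} prove the second claim. Summing over $k$, and using monotonicity for the remaining singular values, gives $\E\sum_k\sigma_k(G')^{-1/2}\le Cp^{3/4}$. H\"older's inequality for Schatten quasi-norms gives
\[
\sum_k\sigma_k(\Delta_n)^{1/3}\le\nF{S_nG_2}^{1/3}\Bigl(\sum_k\sigma_k(G')^{-1/2}\Bigr)^{2/3}\nF{A_n^{-1}}^{1/3}.
\]
The first claim follows from \eqref{eq:AS} and H\"older's inequality with exponents $6,\frac32,6$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:risk}}

Inequality \eqref{eq:tan} follows from \eqref{eq:N} and Lemmas~\ref{lm:op}--\ref{lm:init}. For \eqref{eq:risk}, let $P_n=U^{(n)}(U^{(n)})^\T$, and let $P(T)$ project onto the range of $\begin{bsmallmatrix}I\\T\end{bsmallmatrix}$. The sines of the angles between the ranges of $P(T)$ and $P(T')$ are the singular values of $(I+TT^\T)^{-1/2}(T'-T)(I+T'^\T T')^{-1/2}$. Since $\min\{1,\sigma^2\}\le\sigma^{1/3}$, Lemmas~\ref{lm:op} and~\ref{lm:init} give $\E\nF{P_n-P(T_n)}^2\le Cp\,\omega_n$.

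A singular value decomposition of $T_n$ shows that
\[
\bigl\|P(T_n)-P_*-\begin{bsmallmatrix}0&T_n^\T\\T_n&0\end{bsmallmatrix}\bigr\|_{\mathrm F}\le C\nF{T_n}\min\{1,\|T_n\|_2\}\le C\nF{T_n-N_n}+C\nF{N_n}\min\{1,\|T_n\|_2\}.
\]
By \eqref{eq:N} and Lemmas~\ref{lm:op} and~\ref{lm:lin}, we conclude that
\begin{equation}\label{eq:proj}
P_n=P_*+\begin{bmatrix}0&N_n^\T\\N_n&0\end{bmatrix}+E_n,\qquad \E\nF{E_n}^2\le C(\rho_n\beta_n\varphi^*+p\,\omega_n).
\end{equation}
This proves \eqref{eq:risk}, because $\nF{P_n-P_*}^2=2\nF{\sin\Theta(U^{(n)},U_*)}^2$.\qed

\subsection{Proof of Theorem \ref{thm:opt}}

Under \eqref{eq:size}, condition \eqref{eq:steps} holds, $\delta_N\le\delta$ and $\Gamma_m=4b$. For $2m\le t\le N$, we have $\beta_t=\beta:=2/(\gamma m)$ and $\omega_t\le2\delta$, so $\E\nF{E_t}^2\le C\mathcal R$. This gives \eqref{eq:last}. The tangent version is \eqref{eq:tan} with $\sqrt\delta$ in place of $\delta$.

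Let a bar denote the average over $2m<t\le N$. Put $k=N-2m$ and $Q=U^{(2m)}$, so that \eqref{eq:avg} is $\overline PQ$. Its singular values lie between those of $Q^\T\overline PQ$ and $1$. With $\|\cdot\|_{S_4}$ the Schatten $4$-norm,
\[
\nF{\widehat U-\overline PQ}\le\nF{I-Q^\T\overline PQ}\le\frac1k\sum_t\|(I-P_t)Q\|_{S_4}^2\le\frac1k\sum_t\|P_{2m}-P_t\|_{S_4}^2.
\]
The matrix $(P_t-P_*)^2$ is block diagonal, and up to sign its blocks are the diagonal blocks of $E_t$. Hence $\|P_t-P_*\|_{S_4}^2\le\nF{E_t}$. Using \eqref{eq:proj} again,
\[
\nF{\sin\Theta(\widehat U,U_*)}\le\nF{(I-P_*)\overline P}+\nF{\widehat U-\overline PQ}\le\nF{\overline N}+\frac3k\sum_t\nF{E_t}+2\nF{E_{2m}}.
\]
In $\overline N_{ij}$, each $(y_tx_t^\T)_{ij}$ with $t>2m$ has a coefficient in $[0,1/(g_{ij}k)]$. The variable $(N_{2m})_{ij}$ has a coefficient in $[0,1/(\beta g_{ij}k)]$ and variance at most $\beta h_{ij}/g_{ij}$. Therefore
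\[
\E\nF{\overline N}^2\le\frac\Psi k\Bigl(1+\frac m{2k}\Bigr)\le\frac\Psi{N-3m},
\]
and \eqref{eq:eff} follows.\qed

\section{Proof of Theorem \ref{thm:mem}}\label{sec:lower}

We prove part 1 here and part 2 in the appendix. Constants now depend only on $\gamma_0$, and the auxiliary letters of Section~\ref{sec:upper} are reassigned. We use four known facts.
\begin{itemize}
\item[(F1)] If $\nu_0$ is a standard Gaussian measure and $g$ is $1$-Lipschitz, then $|\E_\nu g-\E_{\nu_0}g|\le\sqrt{2\KL(\nu\|\nu_0)}$ \cite{BGL}.
\item[(F2)] If $\pi$ is uniform on the sphere of radius $\sqrt d$ in $\R^d$ and $\mu$ is a smooth positive density, then $\int\mu\ln\mu\,d\pi\le\int|\nabla\ln\mu|^2\mu\,d\pi$. This is the logarithmic Sobolev inequality \cite{BGL}.
\item[(F3)] If a random unit vector $\omega\in\R^q$ has relative entropy $H$ with respect to the uniform law, then
\[
|\E\omega|^2+\nF{\E\omega\omega^\T-I/q}\le C(H+1)/q.
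\]
This follows from the variational formula for entropy. Indeed, under the uniform law, $\E e^{\ip{b,\omega}}\le e^{|b|^2/(2q)}$, and $\E e^{cq\ip{A,\omega\omega^\T-I/q}}\le2$ when $\nF A\le1$.
\item[(F4)] Let $E_1,\dots,E_k$ be subspaces of $\R^q$ with $\sum_b\Pi_{E_b}\preceq KI$. Let $O\in SO(q)$ be random, and let $O'$ be Haar distributed. Then
\[
\sum_b\KL\bigl(\law(O|_{E_b})\,\|\,\law(O'|_{E_b})\bigr)\le2K\,\KL\bigl(\law(O)\,\|\,\law(O')\bigr).
\]
This is the entropy form of the Brascamp--Lieb inequality on $SO(q)$ \cite{BCLM}.
\end{itemize}

\subsection{Simplification}

We may assume that $d$ is large, $p\le d/\ln d$ and $\gamma^2n\le d\ln d$, since otherwise \eqref{eq:lower} is trivial. Take $u_1,\dots,u_p$ to be a uniform orthonormal frame. The left side of \eqref{eq:lower} is then $\E|U^\T u_1|^2$. Condition on the seed, on $u_2,\dots,u_p$, and on the components of the samples along these vectors. What remains is a deterministic algorithm for one uniform spike in dimension $d-p+1$. Replacing $d$ by $d-p+1$ changes the right side of \eqref{eq:lower} by a bounded factor.

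So let $x$ have the uniform law $\pi$ on the sphere of radius $\sqrt d$, and let the samples be $\mathcal N(0,I+\gamma xx^\T/d)$. It suffices to prove, for $1\le n\le C\gamma^{-2}d\ln d$ and any output projector $\widehat P$ of rank at most $p$, that
\begin{equation}\label{eq:goal}
\E|\widehat Px|^2\le Cp+CL^{11}m\,e^{\gamma^2n/d},\qquad\text{where } L=\ln d,\quad m=1+M/d.
\end{equation}

Divide the stream into $J=\lceil n/B\rceil\le CL^5$ blocks of $B=\lfloor d/(\gamma^2L^4)\rfloor$ samples, padding the last block with unused samples. Put
\[
\varepsilon=\gamma^2B/d\in[L^{-4}/2,L^{-4}],\qquad\theta=\gamma/(1+\gamma).
\]
Call an event \emph{negligible} if its probability is at most $Ce^{-cd/L^4}$.

Let $Z\in\R^{B\times d}$ be one block. Write $\nu_x$ for its law given $x$, and $\nu_0$ for the standard Gaussian law. Then
\[
q_x(Z):=\frac{d\nu_x}{d\nu_0}(Z)=\text{const}\cdot e^{x^\T Wx/2},\qquad W=\frac\theta d(Z^\T Z-BI).
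\]
We can write $Z=G\Sigma^{1/2}$ with $G$ standard Gaussian. Then $\|Z\|_2^2\le\|G\|_2^2+\gamma|Gx|^2/d$ and $\lambda_{\min}(Z^\T Z)\ge\lambda_{\min}(G^\T G)$. Outside a negligible event, $|Gx|/\sqrt d\le\sqrt B+\sqrt{\varepsilon d}$, and $\bigl||Gv|-\sqrt B\bigr|\le\sqrt d+\sqrt{\varepsilon d}$ for all unit $v$ \cite{Ver}. Since $\gamma\sqrt{B/d}=\sqrt\varepsilon$, the rotation invariant event
\[
\mathbb T=\{\|W\|_2\le\theta'\},\qquad\theta'=\theta+C\sqrt\varepsilon\le1-c,
\]
has a negligible complement.

The \emph{message} $f$ of a block is the state at its end if $Z\in\mathbb T$, and a symbol $\perp$ otherwise. After $\perp$, restart from a fixed state. This changes the output only on a negligible event. Given the earlier messages, $f$ is a function of $Z$ with entropy at most $M+1$. Let $\ell_f(x)$ be the probability of the value $f$ under $\nu_x$. After null values are discarded, each $\ell_f$ is smooth and positive, and $\ell_\perp$ is constant.

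All derivatives are taken on the sphere. Put
\[
P_x=I-xx^\T/d,\quad\kappa=x^\T Wx/d,\quad\xi=\nabla\ln q_x=(W-\kappa I)x,\quad
\Xi=\frac{\nabla^2q_x}{q_x}=\xi\xi^\T+P_x(W-\kappa I)P_x.
\]
Differentiation under the integral gives $\E[\xi\mid x]=0$, $\E[\Xi\mid x]=0$, and
\begin{equation}\label{eq:score}
a:=\nabla\ln\ell_f=\E[\xi\mid f,x],\qquad\nabla^2\ln\ell_f=\E[\Xi\mid f,x]-aa^\T\succeq-2I.
\end{equation}
The last inequality holds because a conditional covariance is positive semidefinite and $\|W\|_2\le1$ on $\mathbb T$. Both derivatives vanish when $f=\perp$. With $\kappa_0=\varepsilon/(1+\gamma)$ and independent chi-square variables, a direct computation gives
\begin{equation}\label{eq:chi}
\E\kappa=\kappa_0,\qquad\operatorname{var}\kappa=2\varepsilon/d,\qquad|\xi|^2\sim\kappa_0\,\chi^2_B\,\chi^2_{d-1}/B.
\end{equation}

\subsection{Increment of the Information by One Block}

In this subsection we condition on the earlier messages. The density $\mu$ of $x$ is proportional to the product of their likelihoods, so $\nabla^2\ln\mu\succeq-2JI$. Put
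\[
s=\nabla\ln\mu(x),\qquad\cF=\E|s|^2.
\]
Write $\mu_Z$ and $\mu_f$ for the laws of $x$ given $Z$ and given $f$. Our aim is to show that $\E|a|^2$ is essentially at most $\varepsilon\cF$.

Let $\overline W$ be $W$ with its eigenvalues clipped to $[-\theta',\theta']$, and define
\[
\Phi=\bigl((1+\kappa_0)I-\overline W\bigr)^{-1}-I.
\]

\begin{lemma}\label{lm:Phi}
We have $\|\Phi\|_2\le C$. The maps $Z\mapsto\overline W$ and $Z\mapsto\Phi$ are $(C/\sqrt d)$-Lipschitz in Frobenius norm. Moreover, $\E_{\nu_0}\Phi=\phi_0I$ with $|\phi_0|\le C\sqrt\varepsilon$, and
\begin{equation}\label{eq:rate}
\E|\Phi s|^2\le(1+C\sqrt\varepsilon)\,\varepsilon\cF.
\end{equation}
\end{lemma}

\begin{proof}
The norm bound follows from $\theta'\le1-c$. Both matrices are obtained by applying scalar functions to $(Z^\T Z)^{1/2}$. These functions have Lipschitz constant at most $C(\theta/d)(B+\theta'd/\theta)^{1/2}\le C/\sqrt d$. Applied to symmetric matrices, they have the same constant in Frobenius norm. Also $Z\mapsto(Z^\T Z)^{1/2}$ is $\sqrt2$-Lipschitz \cite{AY}.

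We have $\E\nF{Z^\T Z-BI}^2=B^2\gamma^2+B((\tr\Sigma)^2+\tr\Sigma^2)$. Hence $\E\nF W^2\le(1+C/d)\varepsilon d/(1+\gamma)^2$, and this bound also holds under $\nu_0$. Since $\nF\Phi\le\nF{W-\kappa_0I}/(1-\theta')$ and $1/(1-\theta)=1+\gamma$,
\[
\E\nF\Phi^2\le(1+C\sqrt\varepsilon)\,\varepsilon d
\]
under $\nu_0$ and under every $\nu_x$. Rotation invariance of $\nu_0$ gives the claim about $\phi_0$. Given $x$, the vector $s\perp x$ is fixed, and the law of $W$ is invariant under orthogonal maps fixing $x$. Thus $\E[|\Phi s|^2\mid x]\le|s|^2\E\nF\Phi^2/(d-1)$.
\end{proof}

\begin{lemma}\label{lm:stein}
Let $\sigma=s+\xi-(1-1/d)x$ and $e=(1/d-\kappa+\kappa_0)x$. Then $\E|e|^2\le3\varepsilon$, and for every smooth function $g$,
\begin{equation}\label{eq:ibp}
\E[\nabla g+g\sigma\mid Z]=0.
\end{equation}
On $\mathbb T$ we have $\E[\sigma\sigma^\T\mid Z]\preceq CJI$ and
\begin{equation}\label{eq:repr}
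x=(I+\Phi)(s+e-\sigma),\qquad\xi=\Phi(s+e-\sigma)-(\kappa-\kappa_0)x.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $e$ follows from \eqref{eq:chi}. Integration by parts on the sphere gives $\int\nabla g\,d\pi=(1-1/d)\int gx\,d\pi$. This implies \eqref{eq:ibp}, because $\nabla\ln\mu_Z=s+\xi$. Also $s+e-\sigma=((1+\kappa_0)I-W)x$, which gives \eqref{eq:repr}.

For a unit vector $b$, apply \eqref{eq:ibp} to $g=\ip{b,\sigma}$:
\[
\E[\ip{b,\sigma}^2\mid Z]=\E\bigl[-b^\T(\nabla^2\ln\mu_Z)b+\ip{b,x}\ip{b,s+\xi}/d+(1-1/d)|P_xb|^2\bigm|Z\bigr].
\]
On $\mathbb T$, the first term is at most $2J+2$. The second has conditional mean at most $1$, by \eqref{eq:ibp} with $g=\ip{b,x}$. The third is at most $1$.
\end{proof}

Let $D=D(f,x)$ be the matrix whose $i$th row is the gradient of the $i$th coordinate of $a$. Then
\begin{equation}\label{eq:D}
D=\nabla^2\ln\ell_f-xa^\T/d,\qquad\nF D\le Cd,\qquad\E\tr D=-\E|a|^2.
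\end{equation}

\begin{lemma}\label{lm:hess}
$\E\nF D\le C(\E|a|^2+L\varepsilon\cF+LJm)$.
\end{lemma}

\begin{proof}
By \eqref{eq:score} and \eqref{eq:D}, it suffices to bound $\E\nF{\E[\Xi\mid f,x]}$. With $\hat\xi=\xi/|\xi|$, write
\[
\Xi=|\xi|^2\Bigl(\hat\xi\hat\xi^\T-\frac{P_x}{d-1}\Bigr)+P_xWP_x+\Bigl(\frac{|\xi|^2}{d-1}-\kappa\Bigr)P_x.
\]
By \eqref{eq:chi}, the third term has expected norm at most $C$. The second has mean zero given $x$, and $\E\nF{W-\overline W}\le1$. Apply (F1) under $\nu_x$, which costs a factor $\sqrt{1+\gamma}$, and use $\mathrm I(Z;f\mid x)\le M+1$. By Lemma~\ref{lm:Phi}, the second term contributes at most $C\sqrt m$.

For the first term, $|\xi|^2\le2\varepsilon d$ outside a negligible event. So it is enough to find a $\sigma$-algebra $\mathcal G$, for which $f,x,|\xi|$ are measurable, such that
\begin{equation}\label{eq:dir}
d\,\E\Bigl\|\E[\hat\xi\hat\xi^\T\mid\mathcal G]-\frac{P_x}{d-1}\Bigr\|_{\mathrm F}\le CL\Bigl(\cF+\frac{Jm}\varepsilon\Bigr).
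\end{equation}

\emph{Step 1: replicas in the eigenbasis.}
Write $W=O\Lambda O^\T$ with $\Lambda$ diagonal and ordered, choosing $O\in SO(d)$ uniformly among the possible matrices. Under $\nu_0$, $O$ is Haar distributed and independent of $\Lambda$. Let $k=\lfloor\varepsilon d/J\rfloor$. Given $(Z,O)$, let $x_1=x,x_2,\dots,x_k$ be independent with law $\mu_Z$, and put $y_b=O^\T x_b$.

The likelihood $q_{x_1}(Z)$ depends only on $(\Lambda,y_1)$. Hence, given $(\Lambda,y_1)$, the density of $O$ with respect to Haar measure is $\mu(Oy_1)$. By (F2),
\[
\E\KL(\law(O\mid\Lambda)\,\|\,\mathrm{Haar})+\mathrm I(O;y_1\mid\Lambda)=\E\ln\mu(x)\le\cF.
\]
The $y_b$ are independent given $(\Lambda,O)$, so $\mathrm I(O;y_1,\dots,y_k\mid\Lambda)\le k\,\mathrm I(O;y_1\mid\Lambda)$. Let $\mathcal K$ be generated by $f,\Lambda,y_1,\dots,y_k$. Then
\begin{equation}\label{eq:entO}
\E\KL(\law(O\mid\mathcal K)\,\|\,\mathrm{Haar})\le k\cF+M+1.
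\end{equation}

\emph{Step 2: the replicas are spread out.}
The vectors $v_b=O^\T x_b/\sqrt d$ and $v'_b=O^\T\hat\xi_b$ are orthonormal and are functions of $(\Lambda,y_b)$. Put $S=\sum_b(v_bv_b^\T+v'_bv_b'^\T)$. Let $V$ be spanned by the eigenvectors of $S$ with eigenvalue above $C_0L$, and let $\delta_b=|\Pi_Vv_b|^2+|\Pi_Vv'_b|^2$. We claim that, for large $C_0$,
\begin{equation}\label{eq:mass}
\E\delta_1\le C(\cF+1)/d,\qquad\E\dim V\le C(\cF+1).
\end{equation}

Outside a negligible event, $\mathbb T$ holds and $|\xi|^2\ge c\varepsilon d$. On this good event, \eqref{eq:repr} expresses each of $x/\sqrt d$ and $\hat\xi$ as $t+t'$, where $t$ is the term containing $\sigma$. On the negligible event, and also when $|t'|>1$, put $t=0$ and let $t'$ be the whole unit vector. Lemmas~\ref{lm:Phi} and~\ref{lm:stein} and \eqref{eq:chi} give
\[
|t|\le2,\qquad\E[tt^\T\mid Z]\preceq\frac{CJ}{\varepsilon d}I,\qquad\E|t'|^2\le\frac{C(\cF+1)}d.
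\]
Sum over both vectors and all replicas. Given $Z$, the matrix $\sum tt^\T$ is a sum of $k$ independent positive semidefinite matrices of norm at most $8$, and its mean has norm at most $C$. By the matrix Chernoff inequality \cite{Tro}, its norm is at most $C_1L$ with probability at least $1-d^{-2}$. In that case, with $C_0=4C_1$,
\[
\tr(\Pi_VS)\le2C_1L\dim V+2\sum|t'|^2\le\tfrac12\tr(\Pi_VS)+2\sum|t'|^2.
\]
Otherwise we use $\tr S=2k$. Since $\dim V\le\tr(\Pi_VS)=\sum_b\delta_b$, exchangeability gives \eqref{eq:mass}. Note also that $\dim V\le2k\le d/4$.

\emph{Step 3: subadditivity.}
Let $\mathcal H$ be generated by $\mathcal K$ and $O|_V$. As the reference law of $O$, take Haar measure conditioned on $O|_V$; it is a translate of Haar measure on $SO(V^\perp)$. By the chain rule, the right side of \eqref{eq:entO} also bounds the mean relative entropy of $\law(O\mid\mathcal H)$ with respect to this reference.

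For each $b$ with $\delta_b\le1/2$, let $E_b=\Pi_{V^\perp}\operatorname{span}(v_b,v'_b)$. Then
\[
\Pi_{E_b}\preceq2\Pi_{V^\perp}(v_bv_b^\T+v'_bv_b'^\T)\Pi_{V^\perp},
\]
so these projectors sum to at most $2C_0LI$. Let $H_b$ be the relative entropy of $\law(O|_{E_b}\mid\mathcal H)$ with respect to the reference marginal. By (F4) and exchangeability,
\begin{equation}\label{eq:H}
\E\{H_1;\delta_1\le1/2\}\le CL\Bigl(\cF+\frac{M+1}k\Bigr)\le CL\Bigl(\cF+\frac{Jm}\varepsilon\Bigr).
\end{equation}

\emph{Step 4: conclusion.}
Let $\mathcal G$ be generated by $\mathcal H$ and $x$, and suppose that $\delta_1\le1/2$. The subspace $V'=OV+\R x$ and the vector $z=\Pi_{V'}\hat\xi$ are $\mathcal G$-measurable. Since $v_1\perp v'_1$,
\[
|z|^2=|\Pi_Vv'_1|^2+\frac{\ip{\Pi_Vv_1,\Pi_Vv'_1}^2}{1-|\Pi_Vv_1|^2}\le2\delta_1.
\]
Write $\hat\xi=z+(1-|z|^2)^{1/2}\omega$. Under the reference law, given $x$, the vector $\omega$ is uniform on the unit sphere of $V'^\perp$. Let $H$ be the relative entropy of $\law(\omega\mid\mathcal G)$ with respect to this uniform law. The chain rule gives $\E[H\mid\mathcal H]\le H_1$. Also
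\[
\Bigl\|\frac{\Pi_{V'^\perp}}{\dim V'^\perp}-\frac{P_x}{d-1}\Bigr\|_{\mathrm F}\le\frac{C\sqrt{\dim V}}d.
\]
Expand $\hat\xi\hat\xi^\T$, and use (F3) and $2|z|\,|\E[\omega\mid\mathcal G]|\le|z|^2+|\E[\omega\mid\mathcal G]|^2$. We obtain
\[
d\,\Bigl\|\E[\hat\xi\hat\xi^\T\mid\mathcal G]-\frac{P_x}{d-1}\Bigr\|_{\mathrm F}\le C(d\delta_1+H+\dim V+1).
\]
When $\delta_1>1/2$, the left side is at most $4d\delta_1$. Now \eqref{eq:mass} and \eqref{eq:H} give \eqref{eq:dir}.
\end{proof}

The bound in Lemma~\ref{lm:hess} is larger than the main term $\varepsilon\cF$. The next lemma shows that it enters only with the small factor $\sqrt\varepsilon$.

\begin{lemma}\label{lm:sample}
$\E\ip{\Phi-\phi_0I,D}\le C\bigl(m\E\nF{\E[D\mid Z]}^2\bigr)^{1/2}+C\sqrt\varepsilon\,(1+\E\nF D)$.
\end{lemma}

\begin{proof}
Put $w=\nF D$, $\bar w=1+\E w$ and $\tau=m/(\varepsilon\bar w)$. Given $Z$, draw a Poisson point process $\mathcal P$ on the sphere with intensity $\tau w(f,\cdot)\mu_Z$. Define
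\[
Q=\frac1\tau\sum_{x'\in\mathcal P}\frac{D(f,x')}{w(f,x')}.
\]
This matrix is a function of $(f,\mathcal P)$, and
\begin{equation}\label{eq:Q}
\E[Q\mid Z]=\E[D\mid Z],\qquad\E\nF Q^2=\E\nF{\E[D\mid Z]}^2+\tau^{-1}\E w.
\end{equation}

We show that $(f,\mathcal P)$ reveals little about $Z$. The relative entropy between Poisson processes with finite intensities $\alpha_1,\alpha_2$ is $\int\ln(d\alpha_1/d\alpha_2)\,d\alpha_1-\int d\alpha_1+\int d\alpha_2$. Compare $\mathcal P$ with the process of intensity $\tau w(f,\cdot)\mu_f$. The total masses cancel on average, so
\[
\mathrm I(Z;\mathcal P\mid f)\le\tau\E[w\iota],\qquad\iota=\ln\frac{d\mu_Z}{d\mu_f}(x)=\ln q_x(Z)+\ln\frac1{\bar q(Z)}+\ln\frac{d\mu}{d\mu_f}(x),
\]
where $\bar q=\int q_x\mu\,d\pi$. The exponentials of the last two summands have mean $1$. For $u=1/(2\gamma_0)$,
\[
\E q_x(Z)^u=[(1+\gamma)^u(1-u\gamma)]^{-B/2}\le e^{\varepsilon d}.
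\]
By H\"older's inequality, $\E e^{u\iota/3}\le e^{\varepsilon d/3}$. Thus $\E(\iota-C\varepsilon d)_+\le Ce^{-\varepsilon d}$. Since $w\le Cd$, we get $\E[w\iota]\le C\varepsilon d\bar w$. By convexity, $\KL(\law(Z)\|\nu_0)\le\frac B2(\gamma-\ln(1+\gamma))\le\varepsilon d$. Altogether,
\[
\E\KL(\law(Z\mid f,\mathcal P)\,\|\,\nu_0)\le\varepsilon d+(M+1)+C\tau\varepsilon d\bar w\le Cdm.
\]
Given $(f,\mathcal P)$, apply (F1) to $Z\mapsto\ip{\Phi,Q}$, using Lemma~\ref{lm:Phi}. Then Cauchy--Schwarz gives
\[
\E\ip{\Phi-\phi_0I,D}=\E\ip{\Phi-\phi_0I,Q}\le C(m\E\nF Q^2)^{1/2}.
\]
Insert \eqref{eq:Q} to finish.
\end{proof}

\begin{lemma}\label{lm:block}
$\E|a|^2\le(1+C/L)\,\varepsilon\cF+CLJm$.
\end{lemma}

\begin{proof}
Put $A=\E|a|^2$. Given $Z$, the message is fixed, so \eqref{eq:ibp} gives $\E[D\mid Z]=-\E[a\sigma^\T\mid Z]$. Since $a$ vanishes outside $\mathbb T$, Lemma~\ref{lm:stein} and Cauchy--Schwarz, applied row by row, give
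\[
\E\nF{\E[D\mid Z]}^2\le CJA.
\]
Since $a\perp x$, identities \eqref{eq:score}, \eqref{eq:repr} and \eqref{eq:D} give
\[
A=\E\ip{a,\xi}=\E\ip{a,\Phi(s+e-\sigma)}=\E\ip{a,\Phi s}+\E\ip{a,\Phi e}+\E\ip{\Phi-\phi_0I,D}-\phi_0A.
\]
By Lemmas~\ref{lm:Phi}--\ref{lm:sample},
\[
A\le\tfrac12A+\tfrac12(1+C\sqrt\varepsilon)\varepsilon\cF+C\sqrt{JmA}+C\sqrt\varepsilon\,(A+L\varepsilon\cF+LJm).
\]
Use $\sqrt\varepsilon\le L^{-2}$ and $2\sqrt{JmA}\le A/L+LJm$, and rearrange.
\end{proof}

\subsection{Proof of Part 1}

Let $s_j$ be the gradient of the log posterior density after $j$ messages, evaluated at $x$. Put $\cF_j=\E|s_j|^2$, so that $\cF_0=0$. We have $s_j=s_{j-1}+a_j$, where $a_j$ has mean zero given $x$ and the earlier messages. Averaging Lemma~\ref{lm:block} over those messages gives
\[
\cF_j\le\bigl(1+(1+C/L)\varepsilon\bigr)\cF_{j-1}+CLJm.
\]
Since $\varepsilon J\le\gamma^2n/d+1\le CL$,
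\[
\cF_J\le CLJ^2m\,e^{\gamma^2n/d}\le CL^{11}m\,e^{\gamma^2n/d}.
\]
The projector $\widehat P$ is determined by the messages. Integration by parts under the final posterior gives
\[
(1-1/d)\E|\widehat Px|^2=\E\tr(\widehat PP_x)+\E\ip{\widehat Px,s_J}\le p+\tfrac12\E|\widehat Px|^2+\tfrac12\cF_J.
\]
This proves \eqref{eq:goal}, and hence \eqref{eq:lower}.\qed

\section{Conclusion}\label{sec:concl}

For sub-Gaussian data, the averaged subspace iteration has the same leading risk as classical PCA. In the spiked model, the cost of limited memory is an initial search of $\gamma^{-2}d\ln(d^2/M)$ samples, which no one-pass algorithm can shorten to first order.

Some questions remain. We locate the threshold only within $O(\gamma^{-2}d\ln\ln d)$, so the lower bound is uninformative when $M\ge d^2/\ln^{11}d$. It also assumes that $\gamma$ is bounded. For general spectra, in particular when $\lambda_1\gg\lambda_p$, we do not claim that condition \eqref{eq:size} is necessary.

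\appendix
\section{Supplementary Proof: Part 2 of Theorem \ref{thm:mem}}

We use a block form of Oja's iteration with extra columns, in the spirit of \cite{MCJ,HP}. Let $L=\ln d$ and $k=\lfloor M/(C_2dL)\rfloor$ with $C_2$ large. Then $cpL^6\le k\le d/L$.

\emph{The algorithm.}
Start with an orthonormal basis $V\in\R^{d\times k}$ of a uniform subspace. For a block $Z$ of $B$ samples, put
\[
\varepsilon=\gamma^2B/d,\qquad A=I+\frac\gamma d(Z^\T Z-BI).
\]
Accumulate $AV$ one sample at a time. Then replace $V$ by an orthonormal basis of a $k$-dimensional subspace containing the computed columns. First run $\lceil\varepsilon^{-1}\ln(d/k)\rceil$ blocks with a common $\varepsilon\in[1/L,2/L]$. Then run one block with $\varepsilon\in[\ln L,2\ln L]$. Finally, form the empirical covariance $\widehat\Sigma_V$ of $V^\T X$ from $\lceil d/\gamma^2\rceil$ fresh samples. Output $V$ times its leading $p$ eigenvectors.

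The number of samples is at most $\gamma^{-2}d\,(\ln(d/k)+C\ln L)$, as required. The algorithm stores $O(dk)$ numbers. Since $\gamma\ge1/d$, the number of updates is polynomial in $d$, and so are all stored values outside an event of probability $d^{-2}$. Thus $O(L)$ bits per number make every accumulated rounding error smaller than $d^{-20}$, and the state fits in $M$ bits.

\emph{One block.}
For $y$ in the current subspace, the next subspace contains a vector
\[
y_+=\frac{y+\varepsilon P_*y+e}{1+\varepsilon},\qquad\Bigl|e-\frac\gamma d(Z^\T Z-B\Sigma)y\Bigr|\le d^{-5}|y|.
\]
Write $y'=P_*y$ and $y''=y-y'$, and split $e$ in the same way. Let $y$ be independent of the block, and put $\tau^2=y^\T\Sigma y$ and $g=Zy$. Then $|g|^2/\tau^2\sim\chi_B^2$. Given $g$,
\[
Z^\T g=|g|^2\Sigma y/\tau^2+|g|\zeta,
\]
where $\zeta$ is a centered Gaussian vector with covariance at most $\Sigma$. As $B\ge cd/L$, Gaussian and chi-square tail bounds show that, with probability $1-O(d^{-2})$,
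\[
|e'|\le C\sqrt{\varepsilon pL/d}\,|y|,\qquad|\ip{e,y''}|\le C\sqrt{\varepsilon L/d}\,|y||y''|,\qquad|e''|\le(1+CL/\sqrt d)\sqrt\varepsilon\,\tau.
\]
Since $\tau^2=|y''|^2+(1+\gamma)|y'|^2$, it follows that
\begin{equation}\label{eq:rec}
|y'_+-y'|\le C\sqrt{\frac{\varepsilon pL}d}\,|y|,\qquad
|y''_+|^2\le(1+d^{-1/3})\Bigl[\frac{|y''|^2}{1+\varepsilon}+\frac{\varepsilon(1+\gamma)|y'|^2}{(1+\varepsilon)^2}\Bigr].
\end{equation}

\emph{All blocks.}
Fix $u\in\{u_1,\dots,u_p\}$. For the analysis, start from $y=VV^\T u/|V^\T u|^2$. Then $y-u$ is uniformly oriented in $u^\perp$. With probability $1-O(d^{-2})$, we have $|y|^2\le2d/k$ and $|y'-u|\le C\sqrt{pL/k}$.

There are at most $CL^2$ short blocks. As long as $|y'|\le2$, inequality \eqref{eq:rec} gives $|y''|^2\le4(1+\varepsilon)^{-j}d/k+C$ after $j$ of them. The total movement of $y'$ is therefore at most $CL^2\sqrt{p/k}\le C/L$, and so $|y'|\le2$ holds throughout. After the short blocks, $|y''|^2\le C$. After the long block, $|y-u|^2\le C/\ln L$. Adding the failure probabilities and summing over $u$, we obtain
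\[
\E\ip{VV^\T,P_*}\ge p(1-C/\ln L).
\]

\emph{Extraction.}
Let $\widehat P$ be the output projector. There is a projector $P'$ of rank $p$, with range inside that of $V$, for which $\ip{P',P_*}=\ip{VV^\T,P_*}$. Among such projectors of rank $p$ inside the range of $V$, $\widehat P$ maximizes the empirical variance. Hence
\[
\ip{\widehat P,P_*}\ge\ip{P',P_*}-\frac{2p}\gamma\|\widehat\Sigma_V-V^\T\Sigma V\|_2.
\]
The last norm has mean at most $C\gamma\sqrt{k/d}\le C\gamma/\sqrt L$ \cite{Ver}. Therefore $\E\ip{\widehat P,P_*}\ge p(1-C/\ln L)$.\qed

\begin{thebibliography}{99}\small
\bibitem{AZL} Z. Allen-Zhu and Y. Li, First efficient convergence for streaming $k$-PCA: a global, gap-free, and near-optimal rate, FOCS 2017.
\bibitem{And} T. W. Anderson, Asymptotic theory for principal component analysis, Ann. Math. Statist. 34 (1963).
\bibitem{AY} H. Araki and S. Yamagami, An inequality for Hilbert--Schmidt norm, Comm. Math. Phys. 81 (1981).
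\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.
\bibitem{BHO} L. P. Barnes, Y. Han and A. \"Ozg\"ur, Lower bounds for learning distributions under communication constraints via Fisher information, J. Mach. Learn. Res. 21 (2020).
\bibitem{BCLM} F. Barthe, D. Cordero-Erausquin, M. Ledoux and B. Maurey, Correlation and Brascamp--Lieb inequalities for Markov semigroups, Int. Math. Res. Not. (2011).
\bibitem{Dey} A. Dey, The phase transition in online PCA depends on $n/d\log(d)$, not $n/d$, arXiv:2607.23914.
\bibitem{DH} R. Dudeja and D. Hsu, Statistical-computational trade-offs in tensor PCA and related problems via communication complexity, arXiv:2204.07526.
\bibitem{GHPS} S. Garg, J. Hastings, C. Pabbaraju and V. Sharan, A unified approach to memory-sample tradeoffs for detecting planted structures, arXiv:2603.00770.
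\bibitem{GKTY} A. Gu, S. Kumar, K. Tian and C. Yang, Gap-free streaming PCA beyond rank-one updates: near-optimal rates and applications to differential privacy, arXiv:2609.26508.
\bibitem{HP} M. Hardt and E. Price, The noisy power method: a meta algorithm with applications, NIPS 2014.
\bibitem{HKZ} D. Hsu, S. Kakade and T. Zhang, A tail inequality for quadratic forms of subgaussian random vectors, Electron. Commun. Probab. 17 (2012).
\bibitem{HNW} D. Huang, J. Niles-Weed and R. Ward, Streaming $k$-PCA: efficient guarantees for Oja's algorithm, beyond rank-one updates, COLT 2021.
\bibitem{JJKNS} P. Jain, C. Jin, S. Kakade, P. Netrapalli and A. Sidford, Streaming PCA: matching matrix Bernstein and near-optimal finite sample guarantees for Oja's algorithm, COLT 2016.
\bibitem{LWLZ} C. J. Li, M. Wang, H. Liu and T. Zhang, Near-optimal stochastic approximation for online principal component estimation, Math. Program. 167 (2018).
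\bibitem{Liang} X. Liang, On the optimality of the Oja's algorithm for online PCA, arXiv:2104.00512.
\bibitem{LGWLL} X. Liang, Z.-C. Guo, L. Wang, R.-C. Li and W.-W. Lin, Nearly optimal stochastic approximation for online principal subspace estimation, arXiv:1711.06644.
\bibitem{MCJ} I. Mitliagkas, C. Caramanis and P. Jain, Memory limited, streaming PCA, NIPS 2013.
\bibitem{Oja} E. Oja, Simplified neuron model as a principal component analyzer, J. Math. Biol. 15 (1982).
\bibitem{OK} E. Oja and J. Karhunen, On stochastic approximation of the eigenvectors and eigenvalues of the expectation of a random matrix, J. Math. Anal. Appl. 106 (1985).
\bibitem{OAI} OpenAI, Posterior replicas and conditional information in Gaussian regression, preprint, 2026, github.com/openai/math.
\bibitem{PRS} T. Pham, A. Rinaldo and P. Sarkar, Streaming PCA: averaging from a geometric perspective, arXiv:2609.23332.
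\bibitem{PJ} B. Polyak and A. Juditsky, Acceleration of stochastic approximation by averaging, SIAM J. Control Optim. 30 (1992).
\bibitem{PX} E. Price and Z. Xun, Spectral guarantees for adversarial streaming PCA, arXiv:2408.10332.
\bibitem{Sha} O. Shamir, Fundamental limits of online and distributed algorithms for statistical learning and estimation, arXiv:1311.3494.
\bibitem{SER} M. Simchowitz, A. El Alaoui and B. Recht, Tight query complexity lower bounds for PCA via finite sample deformed Wigner law, STOC 2018.
\bibitem{Sza} S. J. Szarek, Condition numbers of random matrices, J. Complexity 7 (1991).
\bibitem{Tro} J. A. Tropp, User-friendly tail bounds for sums of random matrices, Found. Comput. Math. 12 (2012).
\bibitem{Ver} R. Vershynin, Introduction to the non-asymptotic analysis of random matrices, in \emph{Compressed Sensing}, Cambridge University Press, 2012.
\bibitem{VL} V. Q. Vu and J. Lei, Minimax sparse principal subspace estimation in high dimensions, Ann. Statist. 41 (2013).
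\bibitem{XL} H. Xu and H. Li, Inference and uncertainty quantification for streaming $r$-PCA, arXiv:2608.18374.
\end{thebibliography}
\end{document}
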